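\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\CE}{\mathcal E}
\newcommand{\CK}{\mathcal K}
\newcommand{\CT}{\mathcal T}
\newcommand{\FC}{\mathfrak C}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title{Hybrid Weyl bound for $\rm GL(2)$ via a trilinear character sum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g$ be a holomorphic or Maass newform of any level and nebentypus, and let $\chi$ be a primitive character of prime modulus $q$. We prove that
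$L(1/2+it,g\otimes\chi)\ll (qt)^{\eps}\big((qt)^{1/3}+q^{3/8}t^{1/6}\big)$.
So the Weyl bound holds in $q$ and $t$ simultaneously for all $q\le t^4$. For $q\le t^{16/5-\delta}$ we save a further power of $qt$.
\end{abstract}
\maketitle

\section{Introduction and statement of result}

Fix a holomorphic or Maass cuspidal newform $g$ of level $M$ and nebentypus $\xi$, with normalized Hecke eigenvalues $\lambda_g(n)$. For a primitive character $\chi$ of modulus $q$ coprime to $M$, put
\[
L(s,g\otimes\chi)=\sum_{n\ge1}\frac{\lambda_g(n)\chi(n)}{n^s}\qquad(\mathrm{Re}\,s>1).
\]
This is the $L$-function of a newform of level $Mq^2$ and nebentypus $\xi\chi^2$. At $s=1/2+it$ with $t\ge1$, the convexity bound is $(qt)^{1/2+\eps}$. The estimate $(qt)^{1/3+\eps}$ is called the hybrid Weyl bound.

For a fixed form of level one, the exponent $1/3$ in $t$ goes back to Good \cite{Good}, Jutila \cite{Jut87} and Meurman \cite{Meu}. Booker, Milinovich and Ng \cite{BMN} treated holomorphic forms of every level. Aggarwal \cite{Agg} then proved $L(1/2+it,g)\ll_{g,\eps}t^{1/3+\eps}$ for holomorphic and Maass forms of every level and nebentypus. When that theorem is applied to $g\otimes\chi$, its implied constant depends on $q$.

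Following Bykovskii \cite{Byk}, Blomer and Harcos \cite{BH} obtained the uniform bound $q^{3/8+\eps}t^{1/2+\eps}$. Fan and Sun \cite{FS} improved it to
\begin{equation}\label{FS}
L(1/2+it,g\otimes\chi)\ll_{g,\eps}(qt)^\eps q^{3/8}t^{1/3}.
\end{equation}
The exponent $1/3$ in $q$ is known for high powers of a fixed prime \cite{BM}, and for central values of certain self-dual twists \cite{CI,PY}. For $M=q=1$, the preprint of Holowinsky, Munshi, Sharma and Streipel \cite{HMSS} states the exponent $1/3-1/174$; see also Munshi's earlier preprint \cite{Mun}.

We make Aggarwal's theorem uniform in $q$, at full Weyl strength, for prime $q\le t^4$. In place of a delta method we start from an inequality. Write $e(x)=e^{2\pi ix}$ and
\[
S_\xi(m,n;c)=\sum_{ad\equiv1\bmod c}\xi(d)\,e\Big(\frac{am+dn}{c}\Big).
\]

\begin{Lemma}\label{positivity}
For $K\ge1$ there is a smooth function $W_K$, supported in $[K,\infty)$ and satisfying $x^jW_K^{(j)}(x)\ll_{g,j}1$, with the following property. Put $H(x)=x^{-1/2}e(2x)W_K(x)$. Then for $q$ prime or $q=1$, and any finitely supported $(\alpha_n)_{n\geq1}$,
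\[
\Big|\sum_n\alpha_n\lambda_g(n)\Big|^2\ll_g qK\sum_n|\alpha_n|^2+qK\,\bigg|\sum_{m,n}\alpha_m\overline{\alpha_n}\sum_{\substack{c\geq1\\ Mq\mid c}}\frac{S_\xi(m,n;c)}{c}H\Big(\frac{\sqrt{mn}}{c}\Big)\bigg|.
\]
\end{Lemma}

From now on $q$ is $1$ or a prime not dividing $M$, $t\ge1$, and $Q=qt$. Let $V$ be smooth and supported in $[1,2]$, with $V^{(j)}\ll_j1$. The approximate functional equation reduces our problem to the sums
\[
S(N)=\sum_n\lambda_g(n)\chi(n)n^{-it}V(n/N),\qquad N\le Q^{1+\eps}.
\]

\begin{Proposition}\label{main prop}
Let $q\le R\le Q$, $1\le P\le Q$ and $k\in\{2,3,4\}$. For $N\le Q^{1+\eps}$ we have
\[
\frac{|S(N)|^2}{N}\ll_{g,\eps}Q^{O(\eps)}\bigg(\frac RP+\frac{QP}{R^{1/2}}\Big(\CE_k^{1/(2k)}+\Big(\frac RQ\Big)^{3/2}\Big)\bigg),
\]
where
\begin{align*}
\CE_k&=\frac1{P^{2k-2}}+\frac1{R^{1/2}}+\frac{R^{5/2}}{P^2Q^2}+\frac{R^2}{Q^2}\qquad(k=2,3),\\
\CE_4&=\Big(1+\frac{R^3}{P^2Q^2}\Big)\bigg(\frac1{P^6}+\frac1{q^3}+\frac1{q^{1/2}}\Big(\frac1{P^{9/2}}+\frac qR+\frac{R^2}{Q^2}\Big)\bigg).
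\end{align*}
\end{Proposition}

The three values of $k$ give the three bounds below. The parameters are chosen in \S\ref{choice}.

\begin{Theorem}\label{main theorem}
Let $g$ be a holomorphic or Maass cuspidal newform of level $M$ and arbitrary nebentypus. Let $\chi$ be primitive modulo $q$, where $q=1$ or $q$ is a prime not dividing $M$. For $t\ge1$,
\begin{equation}\label{part1}
L(1/2+it,g\otimes\chi)\ll_{g,\eps}(qt)^\eps\big((qt)^{1/3}+q^{3/8}t^{1/6}\big).
\end{equation}
In particular, the hybrid Weyl bound holds for $q\le t^4$. Moreover,
\begin{align}
L(1/2+it,g\otimes\chi)&\ll_{g,\eps}(qt)^\eps\big((qt)^{25/76}+q^{3/8}t^{1/5}\big),\label{part2}\\
L(1/2+it,g\otimes\chi)&\ll_{g,\eps}(qt)^\eps\big((qt)^{1/3}q^{-1/54}+(qt)^{15/46}q^{1/184}\big)\qquad\text{if }q\le t^2.\label{part3}
\end{align}
\end{Theorem}

Negative $t$ is covered by complex conjugation. The bound \eqref{part1} contains the theorem of \cite{Agg}. It saves a power over \eqref{FS} whenever $\log q\asymp\log t$, and for $q\ge t^4$ it halves the exponent of $t$. The bound \eqref{part2} is below $(qt)^{1/3}$ by a power throughout $1\le q\le t^{16/5-\delta}$. The bound \eqref{part3} is stronger still for $t^{9/29}<q<t^{10/9}$, and reaches $(qt)^{39/119+\eps}$ at $q\asymp t^{36/83}$.

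\begin{Remark}
We do not obtain the hybrid Weyl bound for $q>t^4$. For bounded $t$, \eqref{part1} is just the Burgess bound. In the case $M=q=1$, the exponent $25/76=1/3-1/228$ is weaker than the one stated in \cite{HMSS}.
\end{Remark}

Several ingredients are due to others. Amplifying \cite{DFI} a second moment at an auxiliary level $q$ is the method of \cite{Byk,BH}. The parameter $K$ plays the part of the square of the spectral length in Jutila's mean square estimate \cite{Jut04}. Our gain over these works comes from cancellation between the off-diagonal terms, which we arrange into a trilinear form. We bound this form by traces of powers of a matrix, a device used for large values by Guth and Maynard \cite{GM} (see also \cite{dFP}). The complete sums are treated as in Fouvry, Kowalski and Michel \cite{FKM}.

\subsection*{Notation}
We put $E=Q^\eps$ and assume that $Q$ is large. The notation $A\prec B$ means $A\ll_{g,\eps}E^{O(1)}B$. A quantity is \emph{negligible} if it is $O_j(Q^{-j})$ for every $j$.

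\section{Proof sketch}

This section is only a guide. We amplify $S(N)$ by primes of size $P$, apply Lemma \ref{positivity} with $K=R/q$, and use Poisson summation in both long variables. With $Y=P^2$ and $X=(PQ/R)^2$, the outcome is roughly
\[
\frac{|S(N)|^2}{N}\ll\frac RP+\frac{QP}{R^{1/2}}\cdot\frac1{XY}\bigg|\sum_{\ell\asymp Y}\sum_{m\asymp X}a(\ell)b(m)c(m-\ell)\,\CK_q(m,m-\ell)\Big(\frac{\sqrt m+\sqrt\ell}{\sqrt m-\sqrt\ell}\Big)^{it}\bigg|.
\]
Here $a,b,c$ are divisor bounded, and $\CK_q$ is a normalized hypergeometric sum modulo $q$.

If $q\le t^2$, we may take $R=Q^{2/3}$ and $P=1$, and trivial estimation gives the Weyl bound. For larger $q$ the constraint $R\ge q$ forces us to amplify. The Weyl bound then requires a saving of $Y^{1/4}$ in the double sum.

We view that sum as a bilinear form in $b$ and $c$. Its matrix is a band of width $Y$, which we cut into blocks. The $2k$-th moment of the singular values of a block is a sum over closed walks of length $2k$. The coefficients $a(\ell)$ are the same in every block, so we can sum over the position of the block by Poisson summation. Degenerate walks form a proportion $Y^{1-k}$, and for the others we typically save $X/R^{1/2}$.

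For $k=2$ and $R=q$ we therefore save $Y^{1/4}$ as soon as $X/Y\ge q^{1/2}$. Since $X/Y=t^2$, this is the condition $q\le t^4$. Larger $k$ gives a larger saving in a shorter range.

\section{Preliminaries on automorphic forms}

\subsection{Holomorphic and Maass forms}
Let $G=SL_2(\mathbb R)$, $\mathbf n(x)=\sm1x01$ and $\mathbf a(y)=\sm{y^{1/2}}00{y^{-1/2}}$. For $h=\sm**uv\in G$ put $j(h)=ui+v$. If $g$ is holomorphic of weight $\kappa$, set $\phi(h)=g(hi)j(h)^{-\kappa}$. If $g$ is a Maass form of weight $\kappa\in\{0,1\}$, set $\phi(h)=g(hi)(j(h)/|j(h)|)^{-\kappa}$.

In both cases $\phi$ is bounded, and $\phi(\gamma h)=\xi(\gamma)\phi(h)$ for $\gamma=\sm abcd\in\Gamma_0(M)$, where $\xi(\gamma)=\xi(d)$. The Fourier expansion of $g$ gives
\begin{equation}\label{whittaker}
\int_0^1\phi(\mathbf n(x)h)e(-nx)\,dx=\frac{\lambda_g(n)}{n^{1/2}}\,\mathcal W(\mathbf a(n)h)\qquad(n\ge1).
\end{equation}
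Here $\mathcal W$ is continuous, and $\mathcal W(\mathbf a(y))$ is not identically zero.

\subsection{Approximate functional equation and Hecke eigenvalues}
By \cite[Theorem 5.3 and Proposition 5.4]{IK} and a smooth partition of unity,
\begin{equation}\label{afe}
L(1/2+it,g\otimes\chi)\prec1+\sup_V\sup_{N\le QE}\frac{|S(N)|}{N^{1/2}},
\end{equation}
where $V$ runs over a family of weights as above with uniform derivative bounds.

The Rankin--Selberg prime number theorem gives $\sum_{P\le p\le2P}|\lambda_g(p)|^2\gg_g P/\log P$ for large $P$ (see \cite{LWY}). Rankin--Selberg theory for the adjoint lift \cite{GJ} gives $\sum_{p\le2P}|\lambda_g(p)|^4\ll_{g,\eps}P^{1+\eps}$. Let $\mathcal P$ be the set of primes in $[P,2P]$ not dividing $Mq$. By H\"older's inequality, for large $P$,
\begin{equation}\label{amp}
\sum_{p\in\mathcal P}|\lambda_g(p)|\gg_{g,\eps}P^{1-\eps}.
\end{equation}

\subsection{Proof of Lemma \ref{positivity}}
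Put $h_{u,v}=\sm{1/v}0uv$. In the coordinates $h=\mathbf n(x)h_{u,v}$, Haar measure is $dx\,du\,dv$. Choose $v_0>0$ with $\mathcal W(h_{0,v_0})\ne0$. Fix a smooth $w\ge0$ of integral $1$, supported in a sufficiently small neighbourhood of $(0,v_0)$, and define
\[
F(\mathbf n(x)h_{u,v})=e(x)\,Kw(Ku,v).
\]
By continuity, $c_K=\iint\mathcal W(h_{u,v})Kw(Ku,v)\,du\,dv$ satisfies $|c_K|\gg_g1$ for all $K\ge1$.

Let $\Gamma=\Gamma_0(Mq)$ and $\Gamma_\infty=\mathbf n(\mathbb Z)$, and put
\[
f(h)=\sum_n\frac{\overline{\alpha_n}}{n^{1/2}}F(\mathbf a(n)h),\qquad \Psi(h)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\overline{\xi(\gamma)}f(\gamma h).
\]
The function $f$ has compact support modulo $\Gamma_\infty$, so there is no question of convergence. Unfolding and \eqref{whittaker} give $\langle\phi,\Psi\rangle=c_K\sum\alpha_n\lambda_g(n)$ in $L^2(\Gamma\backslash G)$. Also $\|\phi\|^2\ll_gq$. By Cauchy--Schwarz and a second unfolding,
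\[
\Big|\sum_n\alpha_n\lambda_g(n)\Big|^2\ll_gq\|\Psi\|^2=q\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\overline{\xi(\gamma)}\int_{\Gamma_\infty\backslash G}f(\gamma h)\overline{f(h)}\,dh.
\]

In the last sum the identity contributes $O(K\sum|\alpha_n|^2)$. Its negative contributes nothing, since $v>0$ on the support of $F$. The terms with $c<0$ add up to the conjugate of those with $c>0$, as one sees by inverting $\gamma$.

For $c>0$ write $\gamma=\mathbf n(a/c)\sigma_c\mathbf n(d/c)$ with $\sigma_c=\sm0{-1/c}c0$. Since $\mathbf a(m)\sigma_c\mathbf a(n)^{-1}=\sigma_\omega$ with $\omega=c/\sqrt{mn}$, these terms add up to
\[
\sum_{m,n}\frac{\overline{\alpha_m}\alpha_n}{\sqrt{mn}}\sum_{Mq\mid c}S_{\overline\xi}(m,n;c)\int_GF(\sigma_\omega h)\overline{F(h)}\,dh.
\]
For $x\neq0$ we have $\sigma_\omega\mathbf n(x)h_{u,v}=\mathbf n(-1/(\omega^2x))h_{u',v'}$, where $u'=\omega/v+\omega xu$ and $v'=\omega xv$. So only $x>0$ contributes, and the substitution $\omega x=e^\theta$ gives
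\[
\int_GF(\sigma_\omega h)\overline{F(h)}\,dh=\frac K\omega\int w^*(K\omega,\theta)\,e\Big(-\frac{2\cosh\theta}\omega\Big)d\theta,
\]
where
\[
w^*(z,\theta)=e^\theta\iint w(z/v+ue^\theta,ve^\theta)\,w(u,v)\,du\,dv.
\]
The function $w^*$ is real, smooth, compactly supported and independent of $K$. It vanishes for $|z|\ge1$. Define $H(x)=\int w^*(K/x,\theta)e(2x\cosh\theta)\,d\theta$. Since $\overline{S_{\overline\xi}}=\xi(-1)S_\xi$, taking conjugates gives the stated inequality.

It remains to check the shape of $H$. With $s=\sinh(\theta/2)$ we have $H(x)=e(2x)\int w^{**}(K/x,s)e(4xs^2)\,ds$ for a fixed $w^{**}\in C_c^\infty(\mathbb R^2)$. By Plancherel's formula in $s$, the last integral equals
\[
\frac{e(1/8)}{\sqrt{8x}}\int\widehat{w^{**}}(K/x,\zeta)\,e\Big(-\frac{\zeta^2}{16x}\Big)d\zeta.
\]
The derivative bounds for $W_K$ follow, because $x\ge K\ge1$ on its support. \qed

\section{Character sums and a spacing estimate}

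For integers with $AD-BC$ coprime to $q$, let
\[
\FC=\FC(A,B,C,D)=\sum_{\substack{u,v\bmod q\\Cuv-Du-Av+B\equiv0}}\overline\chi(u)\chi(v).
\]
For prime $q$ and $z\in\mathbb F_q^\times$ put $\CK(z)=q^{-1/2}\sum_{w_1w_2=z}\overline\chi(1+w_1)\chi(1+w_2)$. Set $\CK_q(m,n)=\CK(1-m/n)$ if $q\nmid mn(m-n)$, and $\CK_q(m,n)=0$ otherwise. For $q=1$ we have $\FC=1$, and we set $\CK_1=1$.

\begin{Lemma}\label{charsum}
Let $q$ be prime. If $q\nmid ABCD$, then $\FC=q^{1/2}\chi(D/A)\CK_q(-BC,-AD)$.

Otherwise the entries divisible by $q$ form a nonempty subset of $\{A,D\}$ or of $\{B,C\}$. For each of these six subsets, $\FC$ is a constant times a unimodular function of $(A,D)$ times a unimodular function of $(B,C)$. The constant has modulus at most $q^{1/2}$ if the subset has one element, and at most $q$ if it has two.
\end{Lemma}

\begin{proof}
In the first case substitute $u=A(1+w_1)/C$ and $v=D(1+w_2)/C$. In the other cases, solving the congruence gives the following values, where $J$ is the Jacobi sum:
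\[
\begin{array}{ll@{\qquad}ll}
\{A\}:&\chi(D^2/(BC))J(\chi,\chi),&\{B\},\{C\}:&-\chi(-D/A),\\[2pt]
\{D\}:&\chi(BC/A^2)J(\overline\chi,\overline\chi),&\{B,C\}:&(q-1)\chi(-D/A),\\[2pt]
\{A,D\}:&\chi(-C/B)\sum_{v\ne0}\chi^2(v).
\end{array}
\]
Each has the stated form.
\end{proof}

Given integers $s_1,\dots,s_k,r_1,\dots,r_k$, put $s_{k+1}=s_1$ and
\begin{equation}\label{Pi}
\Pi(y)=\prod_{j=1}^k\CK_q(y+s_j,y+r_j)\overline{\CK_q(y+s_{j+1},y+r_j)},\qquad\widehat\Pi(h)=\sum_{y\bmod q}\Pi(y)e\Big(\frac{hy}q\Big).
\end{equation}
Call the tuple \emph{degenerate} if $q>1$ and its entries occupy at most $k+1$ residue classes modulo $q$.

\begin{Lemma}\label{products}
We have $|\CK_q|\le2$. For a nondegenerate tuple, $\widehat\Pi(h)\ll_kq^{1/2}$ for all $h$.
\end{Lemma}

\begin{proof}
We may assume that $q$ is prime. The substitution $x_i=-w_iy_i$ shows that
\[
\sum_{\substack{x_i,y_i\in\mathbb F_q^\times\\x_1x_2=zy_1y_2}}\chi(y_1)\overline\chi(y_2)\,e\Big(\frac{x_1+x_2-y_1-y_2}q\Big)=\chi(-1)q^{3/2}\CK(z).
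\]
The left side is the hypergeometric sum with the disjoint parameters $(1,1;\overline\chi,\chi)$. By \cite[Theorem 8.4.2]{Katz}, $\CK$ is up to sign the trace function of a lisse sheaf $\mathcal F$ on $\mathbb P^1\setminus\{0,1,\infty\}$ which has rank two and is tame, geometrically irreducible and pure of weight zero. This gives $|\CK_q|\le2$.

The same theorem describes the local monodromy. At $0$ it is one unipotent Jordan block. At $1$ it is a nontrivial pseudoreflection. At $\infty$ it has the characters $\chi,\overline\chi$, in one Jordan block if they coincide. So it is nonscalar at all three points. The geometric monodromy group is irreducible and contains a nontrivial unipotent element, and hence contains $SL_2$.

Consider the closed walk $s_1,r_1,s_2,\dots,r_k,s_1$ in $\mathbb F_q$. If two consecutive vertices coincide then $\Pi=0$, so assume that they do not. Each step, with endpoints $\{s,r\}$, corresponds to a pullback of $\mathcal F$ or its dual by a M\"obius map. This pullback has nonscalar local monodromy exactly at $-s$, $-r$ and $\infty$.

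The walk visits at least $k+2$ vertices, so it uses at least $k+1$ distinct unordered edges. It has $2k$ steps, so some edge is used exactly once. Twisting by a rank one sheaf does not change the points of nonscalar monodromy. So the sheaf of that edge is not geometrically isomorphic to a twist of any other factor or of its dual.

Now apply the Goursat--Kolchin--Ribet criterion \cite[Proposition 1.8.2]{Katz} to one factor from each twist class. It shows that the joint geometric monodromy group of the $2k$ factors and the sheaf of $e(hy/q)$ contains a copy of $SL_2$ acting on that one factor alone. The tensor product therefore has no geometric coinvariants. Its rank, number of singular points and Swan conductors are $O_k(1)$. Deligne's theorem \cite{Del} and the Euler--Poincar\'e formula give the bound.\end{proof}

\begin{Lemma}\label{spacing}
Put $\tau_2=1$, $\tau_3=2$ and $\tau_4=9/4$. Let $k\in\{2,3,4\}$, $Y\geq1$ and $\Delta>0$. The number of integers $\ell_1,\ell_1',\dots,\ell_k,\ell_k'\in[Y,4Y]$ with $\sum\ell_j=\sum\ell_j'$ and
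\begin{equation}\label{delta}
|\delta|\le\Delta,\qquad\text{where}\quad\delta=Y^{-1/2}\sum_{j=1}^k\Big(\sqrt{\ell_j}-\sqrt{\ell_j'}\Big),
\end{equation}
is $O(Y^{2k-1+\eps}(\Delta+Y^{-\tau_k}))$.
\end{Lemma}

\begin{proof}
For $k=2$, $\delta$ is a second difference, so $|\delta|\asymp|(\ell_1-\ell_1')(\ell_1-\ell_2')|/Y^2$. The divisor bound finishes this case.

For $k=3,4$ we may assume $\Delta\ge Y^{-\tau_k}$. Put $f(\alpha,\beta)=\sum_{Y\le\ell\le4Y}e(\alpha\ell+\beta\sqrt{\ell/Y})$. Using the Fej\'er kernel, it is enough to show that
\[
\int_0^1\int_{|\beta|\le Y^{\tau_k}}|f|^{2k}\,d\beta\,d\alpha\ll Y^{2k-1+\eps}.
\]
The points $(\ell/Y,\sqrt{\ell/Y})$ are $1/Y$-separated on a parabola. So the discrete restriction theorem \cite[Theorem 2.2]{BD} and periodicity in $\alpha$ give $\int_0^1\int_J|f|^6\ll Y^{5+\eps}$ for every interval $J$ of length $Y^2$. This settles $k=3$. Together with $f\ll Y$, it also settles the range $|\beta|\le Y^2$ for $k=4$.

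For $Y^2\le|\beta|\le Y^{9/4}$, the third derivative test \cite[Theorem 5.11]{Tit} gives
$f\ll Y^{1/2}|\beta|^{1/6}+Y|\beta|^{-1/6}\ll Y^{7/8}$.
This range contributes $O(Y^{7/4}Y^{1/4}Y^{5+\eps})$, as required.
\end{proof}

\section{The set up}

We begin the proof of Proposition \ref{main prop}. Put $K=R/q$, so that $1\le K\le t$. Replacing $P$ by $\lceil PE\rceil$ changes the asserted bound by a factor $E^{O(1)}$. So we assume that $P$ is an integer with $E\le P\ll QE$.

\subsection{Amplification}
Let $\mathcal M=\sup_{0<N\le QE}|S(N)|/N^{1/2}$, and fix $N$ with $|S(N)|\ge\mathcal MN^{1/2}/2$. For $p\in\mathcal P$ choose $|z_p|=1$ with $z_p\lambda_g(p)=|\lambda_g(p)|$, and put
\[
\alpha_m=\sum_{\substack{pn=m\\p\in\mathcal P}}z_p\chi(n)n^{-it}V(n/N).
\]
The Hecke relation gives
\[
S(N)\sum_{p\in\mathcal P}|\lambda_g(p)|=\sum_m\alpha_m\lambda_g(m)+\sum_{p\in\mathcal P}z_p\xi(p)\chi(p)p^{-it}S(N/p).
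\]
The last sum is $O(\mathcal M(PN)^{1/2})$, so by \eqref{amp} it can be absorbed into the left side. Since $\sum|\alpha_m|^2\prec PN$, Lemma \ref{positivity} gives
\begin{equation}\label{start}
\mathcal M^2\prec\frac RP+|\mathcal O|,
\end{equation}
where
\[
\mathcal O=\frac{qK}{P^2N}\sum_{p_1,p_2\in\mathcal P}z_{p_1}\overline{z_{p_2}}\sum_{Mq\mid c}\frac1c\sum_{n_1,n_2}\chi(n_1)\overline\chi(n_2)S_\xi(p_1n_1,p_2n_2;c)\,U(n_1,n_2).
\]
Here, with $\ell=p_1p_2$,
\[
U(y_1,y_2)=\Big(\frac{y_1}{y_2}\Big)^{-it}V\Big(\frac{y_1}N\Big)\overline{V\Big(\frac{y_2}N\Big)}H\Big(\frac{\sqrt{\ell y_1y_2}}c\Big).
\]

\subsection{Application of Poisson summation}
Write $c=qC$ and $x=N\sqrt\ell/c$. The support of $H$ forces $x\ge K/2$. We apply Poisson summation modulo $c$ to $n_1$ and $n_2$, with dual variables $A$ and $D$.

The substitution $y_1=N\rho e^\theta$, $y_2=N\rho e^{-\theta}$ shows that $\widehat U(A/c,D/c)=N^2x^{-1/2}I$, where
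\begin{equation}\label{I}
I=\iint\mathcal V(\rho,\theta)\,e\Big(\rho\psi(\theta)-\frac{t\theta}\pi\Big)d\rho\,d\theta,\qquad\psi(\theta)=2x-\frac x{\sqrt\ell}\big(Ae^\theta+De^{-\theta}\big).
\end{equation}
The weight $\mathcal V=2\rho^{1/2}V(\rho e^\theta)\overline{V(\rho e^{-\theta})}W_K(x\rho)$ is supported in $1\le\rho\le2$, $|\theta|\le1/2$. It has bounded derivatives in $\rho$, $\theta$ and $\log x$. Integration by parts in $y_1,y_2$ lets us discard $|A|+|D|>Q^{10}$.

The sum $\sum_{n\bmod qC}\chi(n)e(nh/(qC))$ equals $C\tau(\chi)\overline\chi(h/C)$ if $C\mid h$, and vanishes otherwise. So the complete sum over $n_1,n_2$ is $\chi(-1)qC^2$ times
\begin{equation}\label{complete}
\sum_{\substack{ad\equiv1\bmod qC\\C\mid p_1a+A,\ C\mid p_2d+D}}\xi(d)\,\overline\chi\Big(\frac{p_1a+A}C\Big)\chi\Big(\frac{p_2d+D}C\Big).
\end{equation}
This vanishes unless $AD-BC=\ell$ for an integer $B$.

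Write $C=C'C''$ with $C'\mid\ell^\infty$ and $(C'',\ell)=1$. Let $\varrho$ count the solutions of $ad\equiv1$, $p_1a\equiv-A$, $p_2d\equiv-D$ modulo $C'$. Then $\varrho=1$ if $(\ell,C)=1$, and always $\varrho\le(p_1,p_2,C)$.

Modulo $qC''$, put $p_1a\equiv Cu-A$ and $p_2d\equiv Cv-D$, with $u,v$ modulo $q$. The condition $ad\equiv1$ becomes $Cuv-Du-Av+B\equiv0\bmod q$. Since $M\mid C''$, the sum \eqref{complete} equals $\varrho\,\xi(-D)\overline\xi(p_2)\FC$. Hence, up to a sign,
\begin{equation}\label{dual}
\mathcal O=\frac K{P^2}\sum_{p_1,p_2\in\mathcal P}\frac{z_{p_1}\overline{z_{p_2}\xi(p_2)}}{\sqrt\ell}\sum_{\substack{AD-BC=\ell\\C>0,\ M\mid C}}\varrho\,\xi(D)\,\FC\,x^{1/2}I.
\end{equation}
From now on we write
\[
m=-BC,\qquad n=-AD=m-\ell.
\]

\begin{Lemma}\label{count}
Let $1\le Z\le Q^{O(1)}$. The sum of $(1+\varrho)|\FC|$ over the terms of \eqref{dual} with $|m|\le Z$ and $mn\ne0$ is $\prec q^{1/2}P^2Z$. If $Z\ge P^2$, the part with $(\ell,C)>1$ is $\prec q^{1/2}PZ$.
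\end{Lemma}

\begin{proof}
Each pair $(\ell,m)$ arises from $\prec1$ terms. Call the pair exceptional if $q^2\mid m$ or $q^2\mid n$. By Lemmas \ref{charsum} and \ref{products}, $\FC\ll q^{1/2}$ for nonexceptional pairs, and $\FC\ll q$ always.

There are $O(P^2Z)$ pairs. Of these $O(P^2Z/q^2)$ are exceptional, because $0<|n|\ll\max(P^2,Z)$ and each $n$ arises from $O(\min(P^2,Z))$ pairs. This treats the terms with $\varrho\le1$ in the first assertion.

If $p_i\mid C$, then $p_i$ divides both $m$ and $n$. For $Z\ge P^2$ and fixed $\ell$, this leaves $O(Z/P)$ values of $m$, of which $O(Z/(Pq^2))$ are exceptional. This treats the terms with $\varrho\le1$ in the second assertion.

If $\varrho>1$, then $p_1=p_2$ divides $A$ and $D$. So $\ell$ divides $m$ and $n$, and $Z\ge P^2$. There are $O(P)$ such $\ell$, and $\varrho\ll P$. Each has $O(Z/P^2)$ values of $m$, of which $O(Z/(Pq)^2)$ are exceptional. These terms contribute $\prec q^{1/2}Z$.
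\end{proof}

\section{Analysis of the integral $I$}

Put $\mu=4mx^2/\ell$ and $\Theta=t+x^{1/2}$.

\begin{Lemma}\label{integral}
\emph{(a)} We have $I\prec1/\Theta$, and $I$ is negligible unless $|m|\prec(P\Theta/x)^2$. If $m=0$, it is negligible unless $t^2\prec x$. If $n=0$, it is negligible unless $|A|+|D|\prec P$.

\emph{(b)} Suppose $x\ll t/E^2$. Then $I$ is negligible unless $\mu>0$, $\mu\asymp t^2$, $D>0$ and $D\asymp\sqrt m$. In any such range,
\[
I=\frac1t\Big(\frac{\sqrt m+\sqrt\ell}D\Big)^{2it}\,\mathcal U\Big(\log\mu,\log x,\log\frac D{\sqrt m}\Big),
\]
where $\mathcal U$ and all its derivatives are bounded.
\end{Lemma}

\begin{proof}
From \eqref{I},
\begin{equation}\label{ode}
\psi''=\psi-2x,\qquad(\psi')^2=\psi^2-4x\psi+\mu.
\end{equation}
The $\rho$-integral decays rapidly in $|\psi|$. So we may insert a smooth cutoff in $\psi/E$, supported where $|\psi|\le2E$. Put $\Delta=|\mu|^{1/2}+(E^3x)^{1/2}$.

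On the new support, \eqref{ode} gives $(\psi')^2=\mu+O(E^2x)$ and $\psi^{(j)}\ll E(\Delta/E)^j$ for $j\ge1$. Thus if $|\rho\psi'-t/\pi|\gg\Delta$ there, each integration by parts in $\theta$ saves a factor $E$. It follows that $I$ is negligible unless
\begin{equation}\label{support}
t\ll\Delta,\qquad\text{and either}\quad|\mu|\le E^3x\quad\text{or}\quad0<\mu\ll t^2.
\end{equation}

The $\theta$-support lies in $O(1)$ intervals on which $|\psi|\le2E$. If $|\mu|>E^3x$, then $|\psi'|\asymp\Delta$ on them, so they have length $O(E/\Delta)$. Otherwise they have length $O((E/x)^{1/2})=O(E^2/\Delta)$, because $|\psi''|\ge x$ on them when $x\ge2E$. Since $\Theta\ll\Delta$, we get $I\prec1/\Theta$. The assertions about $m$ follow from \eqref{support}. The assertion about $n=0$ follows from $|\psi|\le2E$. This proves (a).

In (b) we have $E^2\ll t$, because $x\ge1/2$. So $E^3x\ll t^2/E$, and \eqref{support} forces $0<\mu\asymp t^2$. Then $m>\ell$ and $AD<0$, so $\psi'$ has the sign of $D$. If $D<0$, then $|\rho\psi'-t/\pi|\gg\Delta$ and $I$ is negligible.

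If $D>0$, then $\psi$ is increasing, and its zero is
\[
\theta_0=\log\frac D{\sqrt m+\sqrt\ell}=\log\frac D{\sqrt m}-\log\Big(1+\frac{2x}{\sqrt\mu}\Big).
\]
By \eqref{ode}, $\psi(\theta_0+z)=\sqrt\mu\sinh z-2x(\cosh z-1)$. If $|\theta_0|\ge1$, then $|\psi|\gg t$ on the support of $\mathcal V$, and $I$ is negligible.

For $\theta_0\ll1$, put $\widetilde{\mathcal V}(s,\theta)=\int\mathcal V(\rho,\theta)e(\rho s)\,d\rho$. Substituting $\theta=\theta_0+\zeta/t$ in \eqref{I} gives
\[
I=\frac{e^{-2it\theta_0}}t\int\widetilde{\mathcal V}\big(\psi(\theta_0+\zeta/t),\,\theta_0+\zeta/t\big)\,e(-\zeta/\pi)\,d\zeta.
\]
Here $|\psi(\theta_0+\zeta/t)|\asymp|\zeta|$, and its derivatives in $\log\mu$ and $\log x$ are $O(|\zeta|)$. The function $\widetilde{\mathcal V}$ and its derivatives decay rapidly in $s$. So the last integral has the properties claimed for $\mathcal U$.
\end{proof}

We split \eqref{dual} by a smooth partition of unity into $O(\log Q)$ pieces $\mathcal O(x_0)$, on which $x\asymp x_0\gg K$.

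\subsection{Contribution of large $x$}
Let $x_0>t/E^2$. By Lemma \ref{integral}(a), each term of \eqref{dual} is
\[
\prec\frac{Kx_0^{1/2}}{P^3\Theta}\,\varrho|\FC|\ll\frac K{P^3}\,\varrho|\FC|,
\]
and we may assume $|m|\prec Z=(P\Theta/x_0)^2$. Note that $\sum_{p_1,p_2}(p_1,p_2)\ll P^2$.

For $mn\ne0$, Lemma \ref{count} gives $\sum\varrho|\FC|\prec q^{1/2}P^2Z$. The same bound holds for $n=0$, $(A,D)\ne(0,0)$. Indeed, then $m=\ell$, so $P^2\prec Z$, and there are $O(1)$ pairs $(B,C)$ for each $\ell$. The sum of $|\FC|$ over the remaining variable is $\prec q^{1/2}P$ by Lemma \ref{charsum}. Together these terms contribute
\[
\prec Kq^{1/2}P\,\Theta x_0^{-3/2}\prec Kq^{1/2}Pt^{-1/2}.
\]

The terms with $A=D=0$ contribute $\prec qK/P$.

If $m=0$, there are $O(1)$ pairs $(A,D)$ for each $\ell$. Also $C\prec tP/x_0$, and $|\FC|\le q^{1/2}$ unless $q\mid C$. Since $t^2\prec x_0$, these terms contribute $\prec Kq^{1/2}t/x_0\prec Kq^{1/2}/t$. Altogether,
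\begin{equation}\label{large}
\mathcal O(x_0)\prec\frac RP+\frac{QP}{R^{1/2}}\Big(\frac RQ\Big)^{3/2}.
\end{equation}

\subsection{Contribution of small $x$}
Let $x_0\le t/E^2$, and put
\[
Y=P^2,\qquad X=(Pt/x_0)^2\ge E^4Y,\qquad\varphi(m,\ell)=\frac t\pi\artanh\sqrt{\ell/m}.
\]
Let $\CT_q$ denote the supremum of
\begin{equation}\label{tri}
\Big|\sum_{m,n}a(m-n)b(m)c(n)\,\CK_q(m,n)\,e\big(\varphi(m,m-n)\big)\Big|
\end{equation}
over the following coefficients. The sequence $a$ is supported in $[Y,4Y]$, with $|a|\le1$. The sequences $b$ and $c$ are supported on positive integers of size $\asymp X$. One of them is bounded by $1$, and the other has squared $\ell^2$-norm at most $X$. The quantity $\CT_1$ is defined in the same way, with $\CK_1=1$ in place of $\CK_q$.

We claim that
\begin{equation}\label{small}
\mathcal O(x_0)\prec\frac{Kq^{1/2}Pt}{x_0^{3/2}}\Big(\frac1P+\frac{\CT_q+q^{-1/2}\CT_1}{XY}\Big).
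\end{equation}
By Lemma \ref{integral}(b) only $m\asymp X$ matters. By Lemma \ref{count}, replacing $\varrho$ by $1$ costs the term $1/P$.

Next insert the formula of Lemma \ref{integral}(b), with smooth cutoffs in the three arguments of $\mathcal U$, and apply Fourier inversion. This writes the weight as an absolutely convergent integral of products of imaginary powers of $\ell$, $m$, $C$ and $D$. Also
\[
(\sqrt m+\sqrt\ell)^{2it}=n^{it}e(\varphi(m,\ell)).
\]
Collect the factors depending on $(p_1,p_2)$ into $a(\ell)$, those depending on $(B,C)$ into $b(m)$, and those depending on $(A,D)$ into $c(n)$. By Lemma \ref{charsum} and the divisor bound, the terms with $(q,mn)=1$ give $\CT_q$.

In each of the six other cases of Lemma \ref{charsum}, $q^{-1/2}\FC$ can be absorbed into $b$ and $c$. One of these is then $\prec1$. The other is either $\prec1$ and supported on multiples of $q$, or $\prec q^{1/2}$ and supported on multiples of $q^2$. Its squared $\ell^2$-norm is $\prec X/q$. These cases give $q^{-1/2}\CT_1$, which proves \eqref{small}.

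\section{H\"older's inequality and Poisson summation}

\begin{Lemma}\label{trilinear}
For $k\in\{2,3,4\}$ we have $\CT_q\prec XY\mathcal B_k(q,x_0)^{1/(2k)}$, where
\begin{align*}
\mathcal B_k(q,x_0)&=\frac1{Y^{k-1}}+\frac1{(qx_0)^{1/2}}+\frac{(qx_0)^{1/2}}X+\frac YX\qquad(k=2,3),\\
\mathcal B_4(q,x_0)&=\Big(1+\frac{qx_0}X\Big)\bigg(\frac1{Y^3}+\frac1{q^3}+\frac1{q^{1/2}}\Big(\frac1{Y^{9/4}}+\frac1{x_0}+\frac YX\Big)\bigg).
\end{align*}
The same holds with $q$ replaced by $1$.
\end{Lemma}

The proof occupies the next three subsections.

\subsection{Reduction to closed walks}
For $y\in\mathbb Z$ and real $y'\asymp X$, let $\mathbf G(y,y')$ be the matrix with entries
\[
a(s-r)\,\CK_q(y+s,y+r)\,e\big(\varphi(y'+s,s-r)\big)\qquad(1\le s\le Y,\ -4Y\le r\le0).
\]
It depends on $y$ only modulo $q$. Put $b_y=(b(y+s))_s$ and $c_y=(c(y+r))_r$. The sum in \eqref{tri} equals $Y^{-1}\sum_yb_y^{\mathsf T}\mathbf G(y,y)c_y$, and $\sum_y\|b_y\|^2\|c_y\|^2\ll XY^2$.

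The operator norm of a matrix is at most its Schatten norm $\|\mathbf G\|_{2k}=(\tr(\mathbf G\mathbf G^*)^k)^{1/(2k)}$. So the Cauchy--Schwarz and H\"older inequalities give
\begin{equation}\label{holder}
\Big(\frac{\CT_q}{XY}\Big)^{2k}\ll\sup_a\frac1{XY^{2k}}\sum_yw\Big(\frac yX\Big)\|\mathbf G(y,y)\|_{2k}^{2k},
\end{equation}
for a fixed smooth $w\ge0$ of compact support in $(0,\infty)$.

Expand the trace as a sum over tuples $(s_1,r_1,\dots,s_k,r_k)$. Only tuples with $\ell_j=s_j-r_j$ and $\ell_j'=s_{j+1}-r_j$ in $[Y,4Y]$ occur. Each contributes $\Pi(y)e(\Phi(y'))$ to $\|\mathbf G(y,y')\|_{2k}^{2k}$, times a coefficient of modulus at most $1$ that is independent of $y$ and $y'$. Here $\Pi$ is given by \eqref{Pi}, and
\[
\Phi(y)=\sum_{j=1}^k\big(\varphi(y+s_j,\ell_j)-\varphi(y+s_{j+1},\ell_j')\big).
\]
With $\delta$ as in \eqref{delta}, the power series of $\artanh$ gives
\[
\frac{d^i}{dy^i}\Big(\Phi(y)-\frac{t\delta}\pi\Big(\frac Yy\Big)^{1/2}\Big)\ll_i\frac YX\cdot\frac{x_0}{X^i}\qquad(y\asymp X).
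\]
Call the tuple \emph{flat} if $|\delta|\le C_0Y/X$, where $C_0$ is a large constant. For the other tuples, with $F=|\delta|x_0\ll x_0$,
\begin{equation}\label{derivs}
|\Phi'|\asymp F/X,\qquad|\Phi''|\asymp F/X^2,\qquad\Phi^{(i)}\ll_iF/X^i.
\end{equation}

Write $\mathbb E$ for $Y^{-2k}$ times the sum over tuples. A tuple is determined by $s_1$ and the $\ell_j,\ell_j'$, and $\sum\ell_j=\sum\ell_j'$. So Lemma \ref{spacing} and a dyadic decomposition give
\begin{equation}\label{averages}
\mathbb E\,\mathbf 1_{\rm flat}\prec Y^{-\tau_k}+\frac YX,\qquad\mathbb E\,\frac1{1+F}\prec Y^{-\tau_k}+\frac1{x_0}.
\end{equation}
In a degenerate tuple, at least $k-1$ entries are congruent to earlier entries. Hence
\begin{equation}\label{degenerate}
\mathbb E\,\mathbf 1_{\rm degenerate}\ll Y^{1-k}+q^{1-k}.
\end{equation}

\subsection{The cases $k=2$ and $k=3$}
By \eqref{holder} it suffices to bound $\mathbb E|\Sigma|$, where $\Sigma=X^{-1}\sum_yw(y/X)\Pi(y)e(\Phi(y))$. Always $\Sigma\ll1$. So by \eqref{averages} the flat tuples contribute $\prec Y^{1-k}+Y/X$.

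For the other tuples, Poisson summation modulo $q$ gives
\[
\Sigma=\frac1q\sum_{h\in\mathbb Z}\widehat\Pi(h)J_h,\qquad J_h=\frac1X\int w\Big(\frac yX\Big)e\Big(\Phi(y)-\frac{hy}q\Big)dy.
\]
By \eqref{derivs} and the first and second derivative tests, $J_0\ll(1+F)^{-1}$ and $J_h\ll(1+F)^{-1/2}$. By repeated integration by parts, the terms with $|h|>Eq(1+F)/X$ are negligible. Therefore
\begin{equation}\label{Sigma}
\Sigma\prec\frac{\max_h|\widehat\Pi(h)|}q\Big(\frac1{1+F}+\frac{qx_0^{1/2}}X\Big).
\end{equation}
By Lemma \ref{products} and \eqref{averages}, the nondegenerate tuples contribute
\[
\prec Y^{1-k}+\frac1{q^{1/2}x_0}+\frac{(qx_0)^{1/2}}X.
\]

If $q\ge Y$, the degenerate tuples contribute $O(Y^{1-k})$ by \eqref{degenerate}. If $q<Y$, their proportion is $O(1/q)$. Then \eqref{Sigma} with $\widehat\Pi\ll q$ bounds their contribution by
\[
\prec\min\Big(\frac1q,\,Y^{1-k}+\frac1{x_0}\Big)+\frac{x_0^{1/2}}X\le Y^{1-k}+\frac1{(qx_0)^{1/2}}+\frac{x_0^{1/2}}X.
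\]
This proves Lemma \ref{trilinear} for $k=2,3$.

\subsection{The case $k=4$}
Here we separate $y$ from $y'$ before expanding the trace. Put $\Omega=1/q+x_0/X$. The fundamental theorem of calculus, the triangle inequality for $\|\cdot\|_8$ and H\"older's inequality give
\[
\|\mathbf G(y,y)\|_8^8\ll\Omega\int_y^{y+1/\Omega}\big(\|\mathbf G(y,y')\|_8^8+\|\Omega^{-1}\partial_{y'}\mathbf G(y,y')\|_8^8\big)\,dy'.
\]
We have $1/\Omega\le q$ and $1/\Omega\ll X$. So these intervals do not overlap as $y$ runs through one class modulo $q$. For a suitable smooth $w_1\ge0$ of compact support in $(0,\infty)$, the sum over $y$ in \eqref{holder} is therefore
\[
\ll\Omega\sum_{y\bmod q}\int w_1\Big(\frac{y'}X\Big)\big(\|\mathbf G(y,y')\|_8^8+\|\Omega^{-1}\partial_{y'}\mathbf G(y,y')\|_8^8\big)\,dy'.
\]

The entries of $\Omega^{-1}\partial_{y'}\mathbf G$ are those of $\mathbf G$, multiplied by functions of $y'$ whose $i$-th derivatives are $O(X^{-i})$. So both traces can be expanded as before. For each tuple the sum over $y$ is $\widehat\Pi(0)$. The integral is $O(X)$, and by \eqref{derivs} it is $O(X/(1+F))$ unless the tuple is flat. By Lemma \ref{products},
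\[
\Big(\frac{\CT_q}{XY}\Big)^8\ll q\Omega\ \mathbb E\Big(\mathbf 1_{\rm degenerate}+q^{-1/2}\Big(\mathbf 1_{\rm flat}+\frac1{1+F}\Big)\Big).
\]
Now \eqref{averages} and \eqref{degenerate} complete the proof of Lemma \ref{trilinear}. \qed

\subsection{Proof of Proposition \ref{main prop}}
Both $P^{-2k}$ and $q^{-k}\mathcal B_k(1,x_0)$ are $O(\mathcal B_k(q,x_0))$. Since $X=(Pt/x_0)^2$ and $x_0\gg K=R/q$, we also have $\mathcal B_k(q,x_0)\ll(x_0/K)^5\CE_k$. As $5/(2k)<3/2$, \eqref{small} and Lemma \ref{trilinear} give
\[
\mathcal O(x_0)\prec\frac{q^{1/2}Pt}{K^{1/2}}\,\CE_k^{1/(2k)}=\frac{QP}{R^{1/2}}\,\CE_k^{1/(2k)}\qquad(x_0\le t/E^2).
\]
Together with \eqref{large} and \eqref{start}, this proves the proposition. \qed

\subsection{Proof of Theorem \ref{main theorem}}\label{choice}
In each case we choose $R$ and a target $\mathcal X\le R$, and put $P=R/\mathcal X$. By \eqref{afe} and Proposition \ref{main prop}, we have $|L(1/2+it,g\otimes\chi)|^2\prec\mathcal X$ provided that
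\begin{equation}\label{need}
\CE_k+\Big(\frac RQ\Big)^{3k}\ll\Big(\frac{\mathcal X^4}{Q^2R}\Big)^k.
\end{equation}
For $k=2,3$ the second term on the left is at most $\CE_k$.

For \eqref{part1} take $k=2$. If $q\le t^2$, choose $R=\mathcal X=Q^{2/3}$. Then \eqref{need} reads $\CE_2\ll1$, which is clear. If $q>t^2$, choose $R=q$ and $\mathcal X=\max(Q^{2/3},q^{3/4}t^{1/3})\le q$. Then
\[
\CE_2=\frac{\mathcal X^2}{q^2}+\frac1{q^{1/2}}+\frac{\mathcal X^2}{q^{3/2}t^2}+\frac1{t^2}.
\]
The third term dominates the second and fourth, since $\mathcal X^2\ge\max(qt^2,q^{3/2})$. The first and third are at most $\mathcal X^8/(q^6t^4)$, since $\mathcal X^6\ge\max(Q^4,q^{9/2}t^2)$. This is \eqref{need}.

For \eqref{part2} take $k=3$, $R=\max(q,Q^{14/19})$ and
\[
\mathcal X=R^{7/20}Q^{2/5}=\max(Q^{25/38},q^{3/4}t^{2/5}).
\]
The right side of \eqref{need} is $(R/Q)^{6/5}$, which equals the third term of $\CE_3$. It dominates the first, second and fourth terms because $R\ge Q^{14/19}$, $R\ge Q^{12/17}$ and $R\le Q$ respectively.

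For \eqref{part3} take $k=4$ and
\[
W=\min(q^{1/18},Q^{1/46}q^{-3/184})\ge1,\qquad R=Q^{2/3}W^{16/3},\qquad\mathcal X=(Q/W)^{2/3}.
\]
Then $P=W^6$ and $R^3/(P^2Q^2)=W^4$. We have $R\ge q$ because $q\le t^2$. The definition of $W$ gives
\[
q^{-1/2}\le W^{-9},\qquad q^{1/2}/R\le W^{-36},\qquad Q\ge W^{119/2}.
\]
The last inequality implies $R^2/Q^2\le W^{-27}$, and in particular $R\le Q$. Hence the left side of \eqref{need} is $O(W^{-32})$, and the right side equals $W^{-32}$. This completes the proof. \qed

\end{document}
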